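\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cX}{{\cal X}}
\newcommand{\hN}{{\widehat N}}
\newcommand{\Om}{{\Omega}}
\newcommand{\pa}{{\partial}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\Spec}{\mathop{\rm Spec}\nolimits}

\newtheorem{defi}{Definition}
\newtheorem{pred}{Proposition}
\newtheorem{teo}{Theorem}
\newtheorem{cor}{Corollary}

\begin{document}

\begin{center}
{\Large\bf Deformation Quantization of Poisson Varieties\\[0.15cm]
with Rational Singularities.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
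We prove that every Poisson bracket on an affine or projective
complex variety with rational singularities has a deformation
quantization. The bracket is lifted to a relative minimal model and
then to a $\C^*$-variety over it, which is a local complete
intersection outside codimension four. On this locus we construct a
Fedosov resolution by a bundle of formal superdiscs and twist
Kontsevich's quasi-isomorphism by the Fedosov differential. In the
affine case the quantization can be made equivariant under a
connected reductive group. It follows that all Poisson brackets on
affine or projective klt varieties and on reductive quotients of
smooth affine varieties are quantizable, and that a graded Poisson
domain with rational singularities and a bracket of negative degree
has a filtered quantization.\\[0.3cm]
MSC-class: 53D55; 14B05; 14E30; 16S80.
\end{abstract}

\section{Introduction}
Phase spaces obtained by reduction or from moduli problems are seldom
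smooth, and it is a long-standing question how much of Kontsevich's
quantization theorem \cite{K1} survives on singular spaces. Some
hypothesis is needed, since Mathieu \cite{M} found Poisson algebras
with no quantization. Here we settle the existence question for
affine and projective varieties with rational singularities.

We have two aims. The first is to construct Fedosov resolutions of
functions and polyvector fields on a singular local complete
intersection, and to quantize with their help. The second is to
reduce an arbitrary Poisson variety with rational singularities to
this situation by birational geometry. No condition is imposed on
the bracket.

Our method comes from Dolgushev's paper \cite{D}, which builds on
\cite{Fed} and \cite{CFT}. There a manifold is replaced by a bundle
of formal discs with a flat differential, and Kontsevich's
quasi-isomorphism is applied in the fibers and twisted by this
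differential. The result is covariant because the higher structure
maps vanish on linear vector fields. We let the base of the bundle
be an auxiliary formal affine scheme, and we add odd fiber variables
that encode the equations of the singular variety. Covariance then
allows us to take invariants of a torus, which is how we handle
non-Gorenstein points.

For smooth varieties, quantization was established by Kontsevich
\cite{K2} and Yekutieli \cite{Y}. In general it produces a stack of
algebroids rather than a sheaf of algebras. The closest results for
singular varieties concern four classes: finite quotients \cite{D},
affine toric varieties (Filip \cite{Fil}), conical symplectic
singularities (Losev \cite{L}, building on \cite{BK} and \cite{Nam}),
and local complete intersections. The last class is covered by
Pridham's theorem \cite{Pri}, which quantizes derived stacks with
perfect cotangent complex by a different method. The varieties in
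the first three classes have rational singularities. A general
rational singularity belongs to none of the four classes, and to our
knowledge the problem was open even for klt singularities.

The idea of quantizing a large open subset of a terminal model is
taken from \cite{Nam} and \cite{L}. In the symplectic case the bracket
lifts for a simple reason, and the model is smooth outside
codimension four. For a general bracket we obtain the lift from the
extension theorem of Kebekus and Schnell \cite{KS}. The model may
now be singular in codimension three, and this is why we need the
odd variables. Fedosov resolutions of smooth dg manifolds appear in
\cite{LSX}. The way we dispose of curvature follows \cite{CFT},
together with the use of closed scalar forms in \cite{NT} and \cite{BK}.

Our main result is theorem \ref{main} in section 5. It implies that
{\it every affine or projective Poisson variety with rational
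singularities is quantized by a sheaf of algebras}, and it gives an
equivariant star product in the affine case.

Section 2 collects the definitions and the published results that we
use. The Fedosov resolutions are constructed in section 3 and applied
to quantization in section 4. Section 5 contains the main theorem,
its corollaries and its proof. The last section lists some questions
that remain open.

All varieties are irreducible, reduced, quasi-projective and defined
over $\C$. Sheaves are taken in the Zariski topology. We abbreviate
``local complete intersection'' to lci, and we do not display the
signs given by the Koszul rule.

\section{Preliminaries.}
A Poisson structure $\pi$ on a variety $X$ is a Lie bracket
$\{\,,\}$ on $\cO_X$ which is a derivation in each argument. We write
$v_h=\{h,\cdot\,\}$. The variety $X$ has rational singularities if it
is normal and $R^i\rho_*\cO_Z=0$ for all $i>0$, where $\rho:Z\to X$ is
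a resolution of singularities. These sheaves do not depend on the
resolution.

\begin{defi}
A quantization of $(X,\pi)$ is a sheaf $\cA$ of unital associative
$\C[[\hbar]]$-algebras, $\hbar$-adically complete and without
$\hbar$-torsion, with an isomorphism of algebras
$\cA/\hbar\cA\cong\cO_X$ under which $\hbar^{-1}(ab-ba)$ induces the
Poisson bracket. For $X=\Spec R$, a star product is an associative
$\C[[\hbar]]$-bilinear product
$$
f*g=fg+\sum_{k\ge1}\hbar^kC_k(f,g)
$$
on $R[[\hbar]]$ with unit $1$ and with $C_1(f,g)-C_1(g,f)=\{f,g\}$.
\end{defi}

Suppose that an algebraic group acts on $X$ and multiplies $\pi$ by a
character $\chi$. We then let it act on $\hbar$ by $\chi^{-1}$, so that
$\hbar\pi$ is invariant. A star product is called {\it equivariant} if
the group acts on $R[[\hbar]]$ by automorphisms of $*$.

All the modules to which we apply averaging are inverse limits of
rational representations of a reductive group. The Reynolds operator
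is defined on such limits and commutes with continuous equivariant
maps. Thus a solvable linear equation with equivariant coefficients
and invariant right hand side has an invariant solution.

A curved $A_\infty$-structure on a graded space $E$ is a collection
$\mu$ of operations $\mu_n:E^{\otimes n}\to E$, $n\ge0$, of degree
$2-n$, whose Gerstenhaber bracket $[\mu,\mu]$ vanishes. Given such a
structure on $E[[\hbar]]$ and an element $b\in\hbar E^1[[\hbar]]$, we
get another one, $\mu^b$, by inserting $b$ into the operations in all
possible ways. Its curvature satisfies
\begin{equation}\label{bianchi}
\mu^b_0=\sum_{n\ge0}\mu_n(b,\ldots,b)\,,\qquad \mu^b_1(\mu^b_0)=0\,.
\end{equation}
If $\mu_0=0$, then $\mu_1$ is a differential and $\mu_2$ induces an
associative product on its cohomology.

Consider the algebra of functions on a formal superdisc,
$$
\cO_{d|r}=\C[[y^1,\ldots,y^d]]\otimes\wedge(\xi^1,\ldots,\xi^r)\,,
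\qquad \deg y^i=0\,,\quad\deg\xi^a=-1\,.
$$
We grade polyvector fields by giving $\pa/\pa y^i$ degree $1$ and
$\pa/\pa\xi^a$ degree $2$. The Schouten bracket then has degree $-1$,
and Maurer-Cartan elements have degree $2$. A $k$-vector field is an
element which is homogeneous of order $k$ in these symbols, whatever
its degree.

\begin{teo}[Kontsevich \cite{K1}; graded case \cite{CF}]\label{kont}
There is an $L_\infty$-quasi-iso\-mor\-phism $\cU$ from polyvector
fields to polydifferential operators on $\cO_{d|r}$ with the following
properties.
\begin{enumerate}
\item $\cU_1$ is the Hochschild-Kostant-Rosenberg map.
\item Each $\cU_n$ is polydifferential with constant coefficients and
is equivariant under $GL_d\times GL_r$.
\item If $\gamma_i$ is a $k_i$-vector field, then the operator
$\cU_n(\gamma_1,\ldots,\gamma_n)$ has $2+\sum_i(k_i-2)$ arguments, and
it is zero if this number is negative. It vanishes when one of its
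arguments equals $1$.
\item For $n\ge2$, $\cU_n(\gamma_1,\ldots,\gamma_n)=0$ if all the
$\gamma_i$ are vector fields.
\item For $n\ge2$, $\cU_n(\gamma_1,\ldots,\gamma_n)=0$ if one of the
$\gamma_i$ is a linear vector field.
\end{enumerate}
\end{teo}
Properties 3--5 express the vanishing of weights of certain graphs.
The graded formula uses the same weights, so they hold for every $r$.
We normalize the bracket defined by a bivector field $\gamma$ to be
the commutator of the operation $\cU_1(\gamma)$.

We need the following facts from birational geometry. In the first
three, $X$ is a normal variety with an action of a connected linear
algebraic group $G$.

\begin{itemize}
\item[(B1)] There is a projective $G$-equivariant resolution $Z\to X$
to which all local derivations of $\cO_X$ lift. One takes the
functorial resolution; see \cite{Kol} and \cite[Corollary 4.7]{GKK}.

\item[(B2)] There is a projective birational $G$-equivariant morphism
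$Y\to X$ such that $Y$ has terminal singularities and $K_Y$ is nef over
$X$. It is obtained by running the minimal model program for $Z$ over
$X$ \cite{BCHM}. Each step is equivariant because $G$ is connected. We
call $Y$ a {\it minimal model} over $X$.

\item[(B3)] If $X$ is affine, then $mK_Y$ is Cartier and base point
free for some $m>0$ \cite[Theorem 3.24]{KM}.

\item[(B4)] Terminal singularities are rational, hence Cohen-Macaulay,
and they are smooth in codimension two. They are inherited by general
hyperplane sections and by finite normal covers which are \'etale in
codimension one. By a theorem of Reid, a Gorenstein terminal threefold
has only hypersurface singularities. See \cite[Chapter 5]{KM}.
\end{itemize}

\begin{teo}[Kebekus-Schnell, {\cite[Theorem 1.1]{KS}}]\label{ks}
Let $V$ be a reduced complex space of pure dimension $n$, not
necessarily normal, and let $\widetilde V\to V$ be a resolution. A
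holomorphic $p$-form $\alpha$ on $V_{reg}$ extends holomorphically to
$\widetilde V$ if and only if the $n$-forms $\alpha\wedge\beta$ and
$d\alpha\wedge\gamma$ do so for all local K\"ahler differentials
$\beta$ and $\gamma$ on $V$ of degrees $n-p$ and $n-p-1$.
\end{teo}

Finally, we denote by $H^\bullet_{dR}(X)$ the algebraic de Rham
cohomology \cite{H}. It is the hypercohomology of the de Rham complex
of any smooth ambient variety, completed along $X$. It is isomorphic to
$H^\bullet(X,\C)$ and maps functorially to $H^\bullet(X,\cO_X)$. We will
use the condition
\begin{equation}\label{onto}
H^2_{dR}(X)\to H^2(X,\cO_X)\quad\mbox{is surjective.}
\end{equation}
It is trivially true for affine $X$. It also holds for projective $X$
with rational singularities, since these are Du Bois \cite{Kov}.

\section{Fedosov resolutions for a local complete intersection}
In this section $P$ is a normal lci variety with an action of a
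connected reductive group $H$. By \cite{Su} we may embed $P$
equivariantly as a closed subvariety of an invariant open subset $M$
of a projective space. Let $I\subset\cO_M$ be its ideal, $r$ its
codimension, and $d=\dim M$. We begin with the base of the resolution.

\begin{pred}\label{base}
There are a smooth affine $H$-variety $N$, a smooth equivariant
morphism $p:N\to M$, and an equivariant vector bundle $S$ of rank $r$
on $N$ with an equivariant surjection $S\to I\cO_N$, such that
$P'=p^{-1}(P)\to P$ is a composition of two torsors under vector
bundles.
\end{pred}
{\bf Proof.} For large $\ell$ there is an equivariant surjection
$V\otimes\cO_M(-\ell)\to I$, where $V$ is a finite dimensional
representation. On $M\times{\rm Gr}(r,V)$ let $S$ be the tautological
subbundle twisted by $\cO(-\ell)$. Let $N_1$ be the open set on which
$S$ generates the pull-back of $I$. By Nakayama's lemma the part of
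$N_1$ over $P$ is the space of splittings of the surjection of vector
bundles $V\otimes\cO_P(-\ell)\to I/I^2$. This is a torsor under a
vector bundle.

Next we use Jouanolou's device \cite{J}. Embed $N_1$ equivariantly in
a projective space, and choose an invariant space $V_1$ of forms of one
degree whose common zero set on $\overline{N_1}$ is
$\overline{N_1}\setminus N_1$. The resulting morphism
$N_1\to\PP(V_1^*)$ is affine. The rank one projectors of $V_1^*$ form
an affine variety, which is a torsor under a vector bundle over
$\PP(V_1^*)$. We take for $N$ its pull-back to $N_1$. $\Box$

\medskip
Let $\hN$ be the completion of $N$ along the affine variety $P'$, and
let $\Om$ be its de Rham complex. Embed $P'$ in $N\times M$ by the
graph of $p$, and let $\cJ$ be the completion of $\cO_{N\times M}$ along
$P'$. These are sheaves on $P'$, and unlabelled tensor products of such
sheaves are taken over $\cO_{\hN}$. We denote by $d_N$ the de Rham
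differential in the direction of $N$ on $\Om\otimes\cJ$. Let
$\cI\subset\cJ$ be the ideal generated by $I$ through the {\it second}
projection. Then $d_N\cI\subset\Om^1\otimes\cI$.

The conormal bundle of the graph of $p$ is $F=p^*\Om^1_M$. Since $N$ is
affine, we can lift $F$ equivariantly and $\cO_N$-linearly to the
completed ideal of the graph. This identifies $\cJ$ with the completed
symmetric algebra of $F$ over $\cO_{\hN}$. Such a choice plays the role
of the affine connection in \cite{D}.

\begin{defi}
We put
$$
\cE=\Om\otimes\cJ\otimes\wedge S\,,
$$
with $S$ in degree $-1$. In local frames $y^i$ of $F$ and $\xi^a$ of
$S$ this is the algebra of forms on $\hN$ with values in $\cO_{d|r}$.
We denote by $\cT^k$ the sheaf of forms with values in fiberwise
$k$-vector fields, graded by total degree.
\end{defi}

We call an open set $W\subset P$ {\it good} if $W'=p^{-1}(W)$ is
affine. As $P'$ is affine, $P$ is good. So is the preimage of an affine
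open set under any morphism from $P$ to a variety. We write $\cE(W)$ for
$\Gamma(W',\cE)$, and likewise for other sheaves on $P'$.

For a coherent sheaf $\cF$ on $P$ let $\cC^0(\cF)$ be the completion
along $P'$ of its pull-back to $N\times P$. Put
$\cC(\cF)=(\Om\otimes\cC^0(\cF),d_N)$. In particular
$\cC^0(\cO_P)=\cJ/\cI$.

\begin{pred}\label{poin}
For good $W$, pull-back induces an isomorphism
$$
H^\bullet(W,\cF)\cong H^\bullet(\cC(\cF)(W))\,.
$$
Every class in the image of $H^\bullet_{dR}(P)\to H^\bullet(P,\cO_P)$
is represented in $\cC(\cO_P)(P)$ by a closed form from $\Om(P)$.
\end{pred}
{\bf Proof.} Suppose first that $W$ is affine. Then $W'\subset N\times W$
is a closed embedding of smooth affine $W$-schemes. Its formal
neighborhood is therefore isomorphic over $W$ to the formal
neighborhood of the zero section in the normal bundle. The Euler vector
field of this bundle gives an $\cO(W)$-linear homotopy equivalence
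between $\cC(\cO_P)(W)$ and the relative de Rham complex of $W'$ over
$W$. A torsor under a vector bundle over an affine base is trivial.
Hence two more Euler homotopies contract the latter complex to
$\cO(W)$. Tensoring with $\cF(W)$ gives the claim for affine $W$.

The terms of $\cC(\cF)$ are coherent sheaves on a Noetherian formal
scheme, so they have no higher cohomology on affine open sets. The
claim for good $W$ now follows from the \v Cech double complex of an
affine cover of $W$.

Let $\Om_{tot}$ be the de Rham complex of $N\times M$ completed along
$P'$. The pull-back $\Om\to\Om_{tot}$ is a quasi-isomorphism, both
complexes computing $H^\bullet_{dR}(P')$. Killing $\cI$ and the
differentials of functions on $M$ gives a map of complexes
$\Om_{tot}\to\cC(\cO_P)$. Its composition with the pull-back from the
completed de Rham complex of $M$ factors through $\cO_P$. This proves
the second assertion. $\Box$

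\medskip
We now resolve $\cJ/\cI$. Restriction to the graph of $p$ maps $\cI$
onto $I\cO_{\hN}$. Since $S$ is projective, the surjection of
proposition \ref{base} lifts to an equivariant $\cO_{\hN}$-linear map
$s:S\to\cI$. Let $D_0$ be the Koszul differential of $s$. It is the
derivation of $\cE$ which vanishes on $\Om\otimes\cJ$ and equals $s$
on $S$.

Near a point of $P'$ the ideal $\cI$ is generated by a regular sequence
$f_1,\ldots,f_r$ of local equations of $P$, and
$s(\xi^a)=\sum_b c^{ab}f_b$. On the graph of $p$ both the $f_b$ and the
$s(\xi^a)$ become minimal systems of generators of $I\cO_{\hN}$. So the
matrix $c$ is invertible, and
\begin{equation}\label{koszul}
(\cJ\otimes\wedge S,D_0)\ \mbox{ is a resolution of }\ \cJ/\cI\,.
\end{equation}

\begin{teo}\label{fedosov}
There is a continuous $H$-invariant derivation
$$
D=D_0+D_1+D_2+\cdots
$$
of $\cE$ of degree one such that $D_k$ raises the exterior degree by
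$k$, $D=d_N$ on $\Om\otimes\cJ$, and $D^2=0$.
\end{teo}
{\bf Proof.} We work with global sections on the affine formal scheme
$\hN$. Choose a connection on $S$. Together with $d_N$ it defines a
derivation $D_1'$ of $\cE$. The derivation $[D_0,D_1']$ vanishes on
$\Om\otimes\cJ$. Its restriction to $S$ is therefore a linear map, with
values in
$$
\Om^1\otimes\cI=D_0(\Om^1\otimes\cJ\otimes S)\,.
$$
By projectivity we can correct $D_1'$ by a linear map
$S\to\Om^1\otimes\cJ\otimes S$ and obtain $D_1$ with $[D_0,D_1]=0$.

Let $k\ge2$. Suppose that the square of $D'=D_0+\cdots+D_{k-1}$ raises
the exterior degree by at least $k$, and let $\Theta$ be its component
which raises it by exactly $k$. This is a derivation vanishing on
$\Om\otimes\cJ$. The identity $[D',(D')^2]=0$ gives $[D_0,\Theta]=0$.
Since $D_0S\subset\cJ$, the map
$$
\Theta:S\to\Om^k\otimes\cJ\otimes\wedge^{k-1}S
$$
takes values in $D_0$-cycles. These are boundaries by (\ref{koszul}),
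because $k-1\ge1$. So there is a linear map
$D_k:S\to\Om^k\otimes\cJ\otimes\wedge^kS$ with $D_0D_k=-\Theta$ on $S$.
Extend it to a derivation vanishing on $\Om\otimes\cJ$. Then
$[D_0,D_k]+\Theta=0$, and the induction continues. It stops because the
exterior degree is bounded. Averaging makes each choice
invariant. $\Box$

\medskip
We call $D$ the Fedosov differential. Its commutator with fiberwise
vector fields defines a differential on each $\cT^k$, also denoted by
$D$, which is a derivation of the Schouten bracket.

Let $\ve:\cE\to\cC(\cO_P)$ be the algebra map which kills $S$ and $\cI$.
It is a map of complexes. Let $\cX^k$ be the sheaf of skew-symmetric
$k$-derivations of $\cO_P$, that is,
\begin{equation}\label{Xk}
\cX^k=\ker\Big(\wedge^kT_M|_P\to
\wedge^{k-1}T_M|_P\otimes_{\cO_P}(I/I^2)^*\Big)\,.
\end{equation}
The {\it principal part} of a section of $\cT^k$ of degree $k$ is its
component in $\cJ\otimes\wedge^kF^*$. This is the component which
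contains no forms, no $\xi$ and no $\pa/\pa\xi$.

\begin{teo}\label{coh}
For good $W$ the map $\ve$ induces an isomorphism
\begin{equation}\label{HE}
H^\bullet(\cE(W),D)\cong H^\bullet(W,\cO_P)\,.
\end{equation}
For $k\ge1$ we have
\begin{equation}\label{HT}
H^j(\cT^k(P),D)=0\quad(j<k)\,,\qquad
H^k(\cT^k(P),D)\cong\Gamma(P,\cX^k)\,.
\end{equation}
A cocycle corresponds to $\gamma\in\Gamma(P,\cX^k)$ when its principal
part induces the pull-back of $\gamma$ on $\cJ/\cI$.
\end{teo}
{\bf Proof.} We use the finite filtration by exterior degree. By
(\ref{koszul}), $\ve$ is a quasi-isomorphism on the associated graded
complexes. So (\ref{HE}) follows from proposition \ref{poin}.

The part of $(\cT^k,D_0)$ of exterior degree zero has a finite
filtration by the number of symbols $\pa/\pa\xi$. Its graded pieces are
tensor products of the complex (\ref{koszul}) with vector bundles. It
is therefore quasi-isomorphic to its reduction modulo $S$ and $\cI$,
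$$
\cJ/\cI\otimes\wedge^kF^*\longrightarrow
\cJ/\cI\otimes\wedge^{k-1}F^*\otimes S^*\longrightarrow\cdots\,.
$$
This complex starts in degree $k$, and its first map is contraction
with the fiberwise differentials of the generators $s(\xi^a)$ of $\cI$.
The kernel of this map consists of the fiberwise $k$-derivations of
$\cJ/\cI$. By (\ref{Xk}) and flatness of $\cJ/\cI$ over $\cO_P$, it is
$\cC^0(\cX^k)$.

Thus the first page of the spectral sequence has no rows below the
$k$-th, and the $k$-th row is $\cC(\cX^k)(P)$. To find the differential
on this row, recall that a $k$-vector field is evaluated on sections of
$\cJ$ by iterated Schouten brackets. Now $D_1$ is a derivation of the
bracket, equals $d_N$ on $\cJ$, and preserves the ideal generated by
$S$ and $\cI$. So it acts on $k$-derivations of $\cJ/\cI$ as the
commutator with $d_N$, which is the differential of $\cC(\cX^k)$.

There is consequently no cohomology below degree $k$. In degree $k$ we
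get $H^0(\cC(\cX^k)(P))$, which is $\Gamma(P,\cX^k)$ by proposition
\ref{poin}. $\Box$

\medskip
Suppose now that $P$ has a Poisson structure $\pi$, and that $H$
multiplies $\pi$ by a character $\chi$.

\begin{pred}\label{mc}
There is an $H$-invariant series
$$
\Pi=\sum_{k\ge2}\hbar^{k-1}\Pi_k\,,\qquad
\Pi_k\in\cT^k(P)\,,\quad\deg\Pi_k=2\,,
$$
such that $\Pi_2$ corresponds to $\pi$ under (\ref{HT}) and
\begin{equation}\label{MC}
D\Pi+\frac12[\Pi,\Pi]=0\,.
\end{equation}
\end{pred}
{\bf Proof.} Choose a cocycle $\Pi_2$ corresponding to $\pi$, and let
$a$ be its principal part. We must solve successively
$$
D\Pi_k=-\frac12\sum_{i+j=k+1}[\Pi_i,\Pi_j]\,,\qquad k\ge3\,.
$$
By the Jacobi identity and the earlier equations, the right hand side
is a cocycle of degree $3$ in $\cT^k(P)$. For $k\ge4$ it is exact by
(\ref{HT}).

Let $k=3$. Apart from $a$, the terms of $\Pi_2$ of exterior degree zero
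contain both $\xi$ and $\pa/\pa\xi$. Any bracket of one of them with $a$
or with another such term still contains $\xi$. Hence the principal
part of $[\Pi_2,\Pi_2]$ is $[a,a]$. It induces $[\pi,\pi]=0$ on
$\cJ/\cI$, so $[\Pi_2,\Pi_2]$ is exact by (\ref{HT}).

Averaging makes each term $\hbar^{k-1}\Pi_k$ invariant. $\Box$

\section{Quantization of invariants via Fedosov resolutions}
We keep $P$, $H$, $\pi$ and $\chi$ from the previous section. Let
$T\subset\ker\chi$ be a central torus of $H$.

\begin{teo}\label{quant}
Let $q:P\to X$ be a $T$-invariant Poisson morphism to a Poisson variety
$X$ which satisfies (\ref{onto}). Suppose that
\begin{equation}\label{hyp}
q^*:H^i(U,\cO_X)\to H^i(q^{-1}U,\cO_P)^T
\end{equation}
is an isomorphism for $i=0,1,2$ and every open $U\subset X$. Then $X$
has a quantization. If $X$ is an affine $H$-variety and $q$ is
equivariant, then $X$ has an $H$-equivariant star product.
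\end{teo}
{\bf Proof.} There are two steps. We first twist the fiberwise
morphism $\cU$ and obtain a curved $A_\infty$-deformation of the dg
algebra $\cE$. We then remove its curvature and pass to the cohomology
in degree zero of the $T$-invariants.

\subsection{Construction of a curved deformation of $\cE$}
Choose frames of $F$ and $S$ on an open subset of $\hN$. Let $d$ be the
de Rham differential acting on coefficients in these frames. Then
$$
D=d+B\,,
$$
where $B$ is a fiberwise vector field. By property 2 in theorem
\ref{kont}, $\cU$ extends $\Om$-linearly to fiberwise polyvector
fields. The extension commutes with $d$ and does not depend on the
frames.

The equations $D^2=0$ and (\ref{MC}) say that $B+\Pi$ is a
Maurer-Cartan element for the differential $d$. Consider its image
$\sum_n\cU_n(B+\Pi,\ldots,B+\Pi)/n!$. By property 4, the terms without
$\Pi$ add up to $B$. Adding $d$ and the commutative product $m$ of
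$\cE$, we get
\begin{equation}\label{mu}
\mu=m+D+\sum_{i\ge1,\ j\ge0}\frac1{i!\,j!}\,
\cU_{i+j}(\underbrace{\Pi,\ldots,\Pi}_{i},
\underbrace{B,\ldots,B}_{j})\,.
\end{equation}

In contrast with the smooth case, $B$ has a component $D_0$ of exterior
degree zero, so the convergence of (\ref{mu}) needs an argument. The
term containing $\Pi_{k_1},\ldots,\Pi_{k_i}$ and $j$ copies of $B$ has
order $e=\sum_l(k_l-1)$ in $\hbar$. By property 3 it has
\begin{equation}\label{count}
n=e+2-i-j
\end{equation}
arguments, and it vanishes if $n<0$. So only finitely many terms occur
at each order in $\hbar$. The same count applies to the
$L_\infty$-relations. These show that the image of $B+\Pi$ is a
Maurer-Cartan element, which means that $[\mu,\mu]=0$.

\begin{pred}\label{curved}
Formula (\ref{mu}) defines an $H$-invariant curved $A_\infty$-structure
on the sheaf $\cE[[\hbar]]$. The operations $\mu-m-D$ are
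$\Om$-multilinear and vanish when one of their arguments equals $1$.
Moreover,
\begin{equation}\label{orders}
\begin{gathered}
\mu_0=O(\hbar)\,,\qquad \mu_1=D+O(\hbar)\,,\\
\mu_2=m+\hbar\,\cU_1(\Pi_2)+O(\hbar^2)\,,\qquad
\mu_n=O(\hbar^2)\quad(n\ge3)\,.
\end{gathered}
\end{equation}
\end{pred}
{\bf Proof.} We use the covariance argument of \cite{D}. A change of
frames changes $B$ by a linear vector field with coefficients in
$\Om^1$. In the sum in (\ref{mu}), $B$ occurs only as an argument of
maps $\cU_n$ with $n\ge2$. By property 5 the sum is unchanged, so the
local formulas glue. The result depends only on $D$, on $\Pi$ and on
the identification of $\cJ$ with a completed symmetric algebra, and all
three are $H$-invariant. The remaining assertions follow from property
3 and (\ref{count}). $\Box$

\subsection{Removal of the curvature and passage to cohomology}
For an open set $U\subset X$ which is affine or equal to $X$, put
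$E_U=\cE(q^{-1}U)^T$. The operations $\mu_n$ preserve $E_U[[\hbar]]$.
By (\ref{HE}), (\ref{hyp}) and averaging over $T$,
\begin{equation}\label{HEU}
H^i(E_U,D)=H^i(U,\cO_X)\qquad\mbox{for all }i\le2\,.
\end{equation}

\begin{pred}\label{flat}
There are $b\in\hbar E_X^1[[\hbar]]$ and a closed $T$-invariant form
$\omega\in\hbar\,\Om^2(P)[[\hbar]]$ such that $\mu_0^b=\omega$. The
operations $\mu_n^b$ with $n\ge1$ form an $A_\infty$-structure with
zero curvature. If $X$ is affine, one can take $\omega=0$ and $b$
invariant under $H$.
\end{pred}
{\bf Proof.} By proposition \ref{curved}, $1$ is a strict unit for
$\mu$, and hence for every $\mu^b$. Let $\omega$ be a closed scalar
$2$-form. By $\Om$-linearity, $\mu^b_1(\omega)=0$, the two terms with
$\omega$ inserted in $\mu_2^b$ cancel in the $A_\infty$-relations, and
the operations $\mu_n^b$ with $n\ge3$ vanish on $\omega$. This gives the
second assertion once the first is proved.

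We construct $b$ and $\omega$ by induction, starting from
$b=\omega=0$. Suppose that
$$
\mu_0^b-\omega=\hbar^kc+O(\hbar^{k+1})\,,\qquad c\in E_X^2\,,\quad k\ge1\,.
$$
By (\ref{bianchi}), $\mu_1^b$ kills the left hand side, so $Dc=0$. By
(\ref{HEU}) and (\ref{onto}), the class of $c$ comes from
$H^2_{dR}(X)$, and therefore from $H^2_{dR}(P)$. Proposition \ref{poin}
gives
$$
c=\omega_k-Db_k
$$
with $\omega_k$ a closed scalar form. After averaging, $\omega_k$ and
$b_k$ are $T$-invariant. Replacing $b$ by $b+\hbar^kb_k$ and $\omega$ by
$\omega+\hbar^k\omega_k$ reduces the error to $O(\hbar^{k+1})$.

If $X$ is affine, then $H^2(E_X)=0$. We then take $\omega_k=0$ and
average $\hbar^kb_k$ over $H$. $\Box$

\medskip
For an affine open set $U\subset X$ we define
$$
\cA(U)=H^0\big(E_U[[\hbar]],\mu_1^b\big)\,.
$$
This is an associative algebra under $\mu_2^b$, with unit $1$.

By (\ref{HEU}), $H^1(E_U)=0$. So every $D$-cocycle of degree zero
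extends, order by order, to a $\mu_1^b$-cocycle. Choose a linear map
$\iota$ which assigns to $f\in\cO(U)$ such a cocycle lifting $f$, with
$\iota(1)=1$. It induces a $\C[[\hbar]]$-linear map
\begin{equation}\label{iota}
\cO(U)[[\hbar]]\to\cA(U)\,.
\end{equation}
Any $\mu_1^b$-cocycle $z$ of degree zero can be written as
$\iota(f)+\mu_1^b(e)+\hbar z'$, with $z'$ again a cocycle. Iterating
this, we see that (\ref{iota}) is surjective. Since $H^{-1}(E_U)=0$,
the long exact sequence for multiplication by $\hbar$ shows that
$\cA(U)$ has no $\hbar$-torsion. A series with nonzero constant term is
not in the kernel of (\ref{iota}), so the map is also injective.

Thus $\cA(U)$ is complete and torsion free, and
$\cA(U)/\hbar\cA(U)=\cO(U)$ as algebras. By (\ref{orders}),
$\mu_2^b=\mu_2+O(\hbar^2)$. Since $m$ is commutative, the commutator of
$\iota(f)$ and $\iota(g)$ is, modulo $\hbar^2$, equal to $\hbar$ times
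their bracket defined by $\Pi_2$. To identify the class of this bracket
in $H^0(E_U)$, we take its component of exterior degree zero and reduce
it modulo $\cI$. Only the principal part of $\Pi_2$ contributes, and it
gives $\{f,g\}$, because $q$ is a Poisson morphism.

The algebras $\cA(U)$ form a presheaf on affine open sets. For a finite
affine cover of an affine $U$ the augmented \v Cech complex of $\cO_X$
is exact. By induction on $n$, so is that of $\cA/\hbar^n\cA$. Passing
to the limit, we see that $\cA$ satisfies the sheaf axiom on affine
open sets. It therefore extends to a sheaf on $X$, which is a
quantization.

It remains to consider the affine equivariant case. We choose $b$
invariant, so that $\mu^b$ is invariant. Write $\cO(X)$ as a direct sum
of finite dimensional representations, one of which is $\C\cdot1$, and
average $\iota$ on each summand. Then (\ref{iota}) is an equivariant
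isomorphism for $U=X$. It transports the product of $\cA(X)$ to an
equivariant star product. Theorem \ref{quant} is proved. $\Box$

\section{Quantization theorem for rational singularities}
The main theorem requires the vanishing of only the first two higher
direct images.

\begin{teo}\label{main}
Let $(X,\pi)$ be a normal Poisson variety such that
$$
R^1\rho_*\cO_Z=R^2\rho_*\cO_Z=0
$$
for a resolution $\rho:Z\to X$, and suppose that (\ref{onto}) holds.
Then $(X,\pi)$ has a quantization. If $X$ is affine and a connected
reductive group $G$ acts on $X$, multiplying $\pi$ by a character, then
$(X,\pi)$ has a $G$-equivariant star product.
\end{teo}

We postpone the proof and first draw some consequences. The remarks
after (\ref{onto}) give

\begin{cor}\label{rat}
Every Poisson structure on an affine or projective variety with
rational singularities has a quantization.
\end{cor}

A variety $X$ is of klt type if $(X,\Delta)$ is klt for some boundary
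$\Delta$. Such varieties have rational singularities
\cite[Theorem 5.22]{KM}, and so do varieties with symplectic
singularities \cite{Bea}. We obtain

\begin{cor}
Every Poisson structure on an affine or projective variety of klt type
has a quantization. This includes all Poisson structures on klt Fano
varieties, and on affine or projective varieties with symplectic
singularities, conical or not.
\end{cor}

Rational singularities pass to reductive quotients by Boutot's theorem
\cite{Bou}. Hence the results of \cite{D} and \cite{Fil} on finite
quotients and toric varieties have the following common extension in
the affine algebraic setting.

\begin{cor}
Let a reductive group $\Gamma$, possibly disconnected, act on an affine
variety $V$ with rational singularities. Then every Poisson bracket on
$\cO(V)^\Gamma$ has a star product. The bracket need not come from a
bracket on $V$.
\end{cor}

Finally, take $G=\C^*$. If the bracket has degree $-e$, then the
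coefficient $C_k$ of an equivariant star product has degree $-ke$. For
$e>0$ and a non-negative grading, each product $f*g$ is a polynomial in
$\hbar$, and we may put $\hbar=1$.

\begin{cor}
Let $R=\bigoplus_{i\ge0}R_i$ be a finitely generated graded domain with
rational singularities and a Poisson bracket of degree $-e$, where
$e>0$. There is a filtered associative algebra $A$ such that
$[A_{\le i},A_{\le j}]\subset A_{\le i+j-e}$ and ${\rm gr}\,A\cong R$ as
graded Poisson algebras.
\end{cor}

A Poisson structure need not lift to a resolution of singularities.
The proof of the theorem rests on the fact that it does lift to a
minimal model.

\begin{pred}\label{lift}
Let $(X,\pi)$ be any normal Poisson variety and let $Y$ be a minimal
model over $X$. Then $\pi$ extends to a Poisson structure on $Y$.
\end{pred}
{\bf Proof.} We may assume that $X$ is affine of dimension $n\ge2$.
Regard $\pi$ as a rational bivector field on $Y$. Since $Y$ is normal,
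it suffices to show that $\pi$ is regular at the generic point of each
prime divisor $\Delta\subset Y$.

By (B3) there is a section $\sigma$ of a Cartier multiple $mK_Y$ which
does not vanish along $\Delta$. Let $K'$ be a finite extension of the
function field of $X$ obtained by adjoining an $m$-th root $\eta$ of
$\sigma$. Thus $\eta$ is a rational $n$-form over $K'$. Let $X'$ and
$Y'$ be the normalizations of $X$ and $Y$ in $K'$. Choose a resolution
$Z'\to X'$ which dominates $Y'$ and has a morphism $\nu$ to the
resolution $Z$ of (B1). We will prove that the $(n-2)$-form
$$
\alpha=i_\pi\eta
$$
is regular on $Z'$.

As $Y$ is terminal, $\sigma$ is a regular pluricanonical form on $Z$.
For a local volume form $\theta$ on $Z$ we thus have
$\eta=w\,\nu^*\theta$, where $w^m$, and hence $w$, is regular on $Z'$.
This has two consequences.

First, $\alpha$ is regular over the generic points of all prime
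divisors of $X$, where $Z\to X$ is an isomorphism and $\pi$ is regular.
So $\alpha$ is regular on $X'_{reg}$. Second, for $h\in\cO(X)$ the
derivation $v_h$ is regular on $Z$ by (B1). Hence the forms
\begin{equation}\label{adh}
\alpha\wedge dh=\pm\,w\,\nu^*(i_{v_h}\theta)\,,\qquad
d\alpha\wedge dh=d(\alpha\wedge dh)
\end{equation}
are regular on $Z'$.

This controls only the differentials of functions on $X$. We therefore
apply theorem \ref{ks} to a suitable non-normal model of $K'$. Choose a
primitive element $u_0\in\cO(X')$ of $K'$, and a nonzero $g\in\cO(X)$
which vanishes on the images of all polar divisors of $\alpha$ in $Z'$.
Put $u=g^lu_0$. For large $l$ the form $du$ vanishes to high order
along these divisors, so $d\alpha\wedge du$ is regular on $Z'$.

The variety $V=\Spec\cO(X)[u]$ has normalization $X'$ and resolution
$Z'$, and $\alpha$ is regular on $V_{reg}\subset X'_{reg}$. The K\"ahler
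$1$-forms on $V$ are generated by $du$ and the $dh$. The K\"ahler
$2$-forms are generated by the $dh\wedge du$ and the $dh\wedge dh'$. By
(\ref{adh}) and the choice of $u$, the hypotheses of theorem \ref{ks}
are satisfied. So $\alpha$ is regular on $Z'$.

Since $\sigma$ does not vanish along $\Delta$, the map $Y'\to Y$ is
\'etale over the generic point of $\Delta$, and $\eta$ is a volume form
at the points of $Y'$ above it. At these points $Z'\to Y'$ is an
isomorphism. Therefore the regularity of $i_\pi\eta$ implies that of
$\pi$ along $\Delta$. The Jacobi identity holds on $Y$ because it holds
in the function field. $\Box$

\medskip
{\bf Proof of theorem \ref{main}.} If no group is given, let $G$ be
trivial. Choose a $G$-equivariant minimal model $Y$ over $X$, and extend
$\pi$ to $Y$ by proposition \ref{lift}. Consider
$$
Q=\Spec_Y\bigoplus_{j\in{\mathbb Z}}\cO_Y(jK_Y)\,.
$$
The grading gives an action of $T=\C^*$ on $Q$ which commutes with the
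action of $G$. We put $H=G\times T$. We will check the hypotheses of
theorem \ref{quant} for the lci locus $P$ of $Q$.

\smallskip
{\it The singularities of $Q$.} Work over an open subset of $Y$ on
which a positive multiple $mK_Y$ has a nowhere vanishing section
$\sigma$. This section is an invertible function of weight $m$ on $Q$.
Its level set $Y^\sharp=\{\sigma=1\}$ is the cyclic cover of $Y$ on which
an $m$-th root of $\sigma$ is defined. This cover is normal and \'etale
in codimension one, and its canonical class is trivial. By (B4) it is
terminal and Gorenstein. The action map $T\times Y^\sharp\to Q$ is a
finite \'etale cover. Hence $Q$ is a terminal Gorenstein variety, and
all fibers of $Q\to Y$ have dimension one.

The complement of $P$ in $Q$ is closed and $H$-invariant. We claim that
\begin{equation}\label{codim}
{\rm codim}_Q(Q\setminus P)\ge4\,.
\end{equation}
If $\dim Q\le3$, the complement is empty by (B4). Otherwise, suppose
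that it has a component of codimension at most three. Then it meets the
intersection of $Q$ with $\dim Q-3$ general hyperplanes. By (B4) this
intersection is a Gorenstein terminal threefold, and so is an lci. A
local ring is a complete intersection if its quotient by a regular
sequence is one. This is a contradiction, and (\ref{codim}) follows.

\smallskip
{\it The bracket on $Q$.} We use the standard Poisson module structure
of the canonical bundle \cite{Pol}. Over $Y_{reg}$, a local volume form
$\theta$ is a fiber coordinate on $Q$. Extend $\pi$ to a skew-symmetric
biderivation by
$$
\{h,\theta\}=L_{v_h}\theta\,,\qquad h\in\cO_Y\,.
$$
The right hand side is a derivation in $h$, because $v_h(h')+v_{h'}(h)=0$.
The same formula then holds for every local section $h'\theta$, so the
extension does not depend on $\theta$. The Jacobi identity on triples
$(h,h',\theta)$ follows from $[v_h,v_{h'}]=v_{\{h,h'\}}$. On triples
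which contain $\theta$ twice it follows from skew-symmetry.

Since $Q$ is normal and the preimage of the singular locus of $Y$ has
codimension at least two, the bracket extends to $Q$. It is
$T$-invariant. The construction is natural and linear in $\pi$, so $G$
multiplies the bracket by the same character as $\pi$. The projection
$q:P\to X$ is a $T$-invariant and $G$-equivariant Poisson morphism.

\smallskip
{\it The cohomology of $P$.} For an open set $U\subset X$ denote by
$P_U$, $Q_U$, $Y_U$ and $Z_U$ its preimages. For $i\le2$ we have natural
isomorphisms
$$
H^i(P_U,\cO)^T\cong H^i(Q_U,\cO)^T\cong H^i(Y_U,\cO)
\cong H^i(Z_U,\cO)\cong H^i(U,\cO)\,.
$$
The first holds because $Q$ is Cohen-Macaulay: by (\ref{codim}), the
local cohomology of $\cO_Q$ along $Q\setminus P$ vanishes in degrees at
most three. The second holds because $Q\to Y$ is affine and its
functions of weight zero form the sheaf $\cO_Y$. The third holds because
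$Y$ has rational singularities, so both groups can be computed on a
common resolution of $Y$ and $Z$. The last follows from the Leray
spectral sequence and the hypothesis on $\rho$.

Thus (\ref{hyp}) is an isomorphism for $i\le2$, and theorem \ref{quant}
gives both assertions. $\Box$

\section{Concluding remarks.}
Theorem \ref{main} is an existence theorem for associative
deformations. We do not claim that the coefficients $C_k$ can be chosen
bidifferential at the singular points, nor that all quantizations of
$X$ arise from our construction. For conical symplectic singularities
the filtered quantizations are classified in terms of a terminal model
\cite{L}. It would be interesting to have a similar description for an
arbitrary bracket.

The two vanishing hypotheses play different roles. The sheaf
$R^2\rho_*\cO_Z$ receives the local obstructions to removing the
curvature, and $R^1\rho_*\cO_Z$ receives the obstructions to lifting
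functions. Neither hypothesis is necessary, since every affine lci
Poisson variety is quantizable: this is \cite{Pri}, and in the normal
case it is also theorem \ref{quant} with $P=X$. On the other hand,
propositions \ref{lift} and \ref{curved} make no use of these
hypotheses. They attach a curved deformation to every normal Poisson
variety, and this may be a starting point for log canonical
singularities.

Finally, corollary \ref{rat} quantizes every irreducible affine
Hamiltonian reduction which, with its reduced structure, has rational
singularities. The moment map need not be flat. Singular reductions
outside this class are not covered by our argument.

\end{document}
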